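\documentclass[reqno,11pt,a4paper]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{maintheorem}{Theorem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{question*}{Question}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\bbP}{\mathbb P}
\newcommand{\bbE}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\bn}{\mathbf n}
\newcommand{\si}{\sigma}
\newcommand{\La}{\Lambda}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Capa}{Cap}

\begin{document}

\title[Ising interfaces in dimension four and higher]{Rigidity and entropic repulsion of Ising interfaces up to the critical temperature in dimension four and higher}
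\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the Ising model on $\Z^d$ with plus boundary conditions above a horizontal plane and minus boundary conditions below it. For $d\ge3$ the resulting interface is rigid at low temperature. It has long been conjectured that for $d\ge4$ there is no roughening transition, so that rigidity persists all the way to the critical point.

We prove this conjecture. For every $d\ge4$ and every $\beta>\beta_c$, the magnetization approaches its values in the two pure phases exponentially fast in the distance from the plane. In particular, non-translation-invariant Gibbs states exist throughout the ordered phase. Next, we show that at all these temperatures a hard floor of side $L$ repels the interface to a height of order $\log L$. Finally, we construct localized tilted interfaces, which yield uncountably many extremal Gibbs states for $d\ge5$ and every $\beta>\beta_c$, and we extend the existence of non-translation-invariant states to a class of spin systems that includes the Potts model.
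\end{abstract}

\maketitle

\section{Introduction}

The Ising model on a finite set $\La\subset\Z^d$, with boundary condition $\xi\in\{\pm1\}^{\Z^d}$, is the probability measure $\mu^\xi_\La$ on spin configurations $\si$ equal to $\xi$ outside $\La$ that is proportional to
\begin{equation}\label{eq:ising}
\exp\Big(\beta\sum_{x\sim y}\si_x\si_y\Big).
\end{equation}
The sum is over nearest-neighbor pairs meeting $\La$. Above the critical inverse temperature $\beta_c=\beta_c(d)$, the constant boundary conditions lead to two distinct Gibbs states $\mu^+$ and $\mu^-$, with magnetizations $\pm m^*$, $m^*>0$. Write sites as $x=(u,z)\in\Z^{d-1}\times\Z$. An interface between the two phases is imposed by the \emph{Dobrushin boundary condition}
\[
\eta_{(u,z)}=+1\ \text{ if } z\ge1,\qquad \eta_{(u,z)}=-1\ \text{ if } z\le0 .
\]
The interface is \emph{rigid} if it remains visible at the origin as $\La\uparrow\Z^d$, that is, if the limit state is not translation invariant. Otherwise it is \emph{rough}.

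For $d=2$ it is rough at all temperatures \cite{Ai,Hi}. For $d\ge3$, Dobrushin \cite{Dob} proved rigidity at large $\beta$, and van Beijeren \cite{vB} proved it for $\beta>\beta_c(d-1)$. Expectations for the remaining range $\beta_c(d)<\beta\le\beta_c(d-1)$ come from the Solid-On-Solid (SOS) approximation, which replaces the interface by an integer height function on $\Z^{d-1}$. The SOS surface has a roughening transition when $d=3$ \cite{FS}, while for $d\ge4$ it is localized at every temperature \cite{BFL}. Accordingly, the roughening transition of the Ising model is conjectured to be special to $d=3$; see \cite[Section~3.10]{FV} and the introduction of \cite{GL}.

The SOS model also predicts how a rigid interface reacts to a hard floor. At low temperature, \emph{entropic repulsion} lifts it to a height logarithmic in the side $L$ of the floor \cite{BEF}. For $d=3$ the resulting plateau, its limit shape and its cube-root fluctuations were determined by Caputo, Lubetzky, Martinelli, Sly and Toninelli \cite{CLMST}. Their analysis starts from the rigidity of the free surface, and relies on cluster expansions.

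Near $\beta_c$ the Ising interface is not a height function in any useful sense, and these expansions are unavailable. One would like to know whether the SOS picture survives there.

\begin{question*}
Consider the Ising model on $\Z^d$, $d\ge4$, at an arbitrary $\beta>\beta_c$.
\begin{enumerate}[(i)]
\item Is there a Gibbs state that is not translation invariant?
\item Is the Dobrushin interface rigid, with exponential tails?
\item To what height is the interface repelled by a hard floor?
\end{enumerate}
\end{question*}

We answer (i) and (ii) in the affirmative, and we answer (iii) up to multiplicative constants.

\subsection{Main results}
Let $\bar x=(u,1-z)$ be the mirror image of $x=(u,z)$, and call $\La$ \emph{symmetric} if it is invariant under $x\mapsto\bar x$. Let $Q_r=[-r,r]^d\cap\Z^d$. Distances are in the sup norm. Constants $C,c>0$ depend only on $d$ and $\beta$ and may change from line to line.

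\begin{maintheorem}[Rigidity]\label{thm:rigid}
Fix $d\ge4$ and $\beta>\beta_c$. For every finite symmetric $\La$ and every $x=(u,z)\in\La$ with $z\ge1$,
\begin{equation}\label{eq:main}
\mu^\eta_\La(\si_x)=-\mu^\eta_\La(\si_{\bar x})\ \ge\ m^*-Ce^{-cz}.
\end{equation}
As $\La\uparrow\Z^d$ along symmetric sets, $\mu^\eta_\La(\si_{(u,z)})$ converges to a strictly increasing function $m(z)$, and $0<m^*-m(z)\le Ce^{-cz}$ for $z\ge1$. In particular, no limit point of $\mu^\eta_\La$ is translation invariant.
\end{maintheorem}

A geometric form of this result uses the Edwards--Sokal coupling, in which each edge joining equal spins is open with probability $p=1-e^{-2\beta}$. Let $\cC^+$ and $\cC^-$ be the sets of sites joined by open paths to the plus and to the minus boundary spins.

\begin{corollary}\label{cor:FK}
In the setting of Theorem~\ref{thm:rigid}, let $\La=[-L,L]^{d-1}\times[1-L,L]$. Every $x=(u,z)\in Q_{L/2}$ with $z\ge1$ belongs to $\cC^-$ with probability at most $Ce^{-cz}$. Hence, with probability tending to one, $\cC^-\cap Q_{L/2}$ lies below height $C\log L$ and $\cC^+\cap Q_{L/2}$ lies above height $-C\log L$.
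\end{corollary}

When $\La$ lies in the upper half-space, the boundary condition $\eta$ is minus on the floor and plus elsewhere.

\begin{maintheorem}[Entropic Repulsion]\label{thm:floor}
Fix $d\ge4$ and $\beta>\beta_c$, and let $\La=[-L,L]^{d-1}\times[1,L]$. For all large $L$ and all $x=(u,z)\in\La$:
\begin{enumerate}[(i)]
\item if $z\ge C\log L$, then $\mu^\eta_\La(\si_x)\ge m^*-L^{-1}$;
\item if $z\le c\log L$ and $|u|\le L/2$, then $\mu^\eta_\La(\si_x)\le -m^*+L^{-c}$.
\end{enumerate}
\end{maintheorem}

The interface need not be horizontal. It is enough that it contain three coordinate directions. Write $T_y\mu$ for the law of $(\si_{x+y})_{x\in\Z^d}$ under $\mu$.

\begin{maintheorem}[Tilted Interfaces]\label{thm:tilt}
Fix $d\ge4$ and $\beta>\beta_c$. For every unit vector $\bn\in\R^d$ with at least three vanishing coordinates there is a Gibbs state $\mu$ such that $T_y\mu\to\mu^\pm$ as $\bn\cdot y\to\pm\infty$. Consequently, for $d\ge5$ there are uncountably many extremal Gibbs states.
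\end{maintheorem}

Our last result requires neither symmetry nor correlation inequalities. Consider spins $S_x=(S^1_x,\dots,S^N_x)$ with a compactly supported a priori measure on $\R^N$ and weight $\exp(\beta\sum_{x\sim y}S_x\cdot S_y)$, $\beta>0$. Let $\cM$ be the set of values taken by $\mu(S^1_0)$ as $\mu$ ranges over the translation-ergodic Gibbs states.

\begin{maintheorem}[General Spin Systems]\label{thm:general}
If $d\ge4$ and $\cM$ is not an interval, then there is a Gibbs state that is not translation invariant.
\end{maintheorem}

For the $q$-state Potts model the spins are the basis vectors of $\R^q$. For all but countably many $\beta>\beta_c$ its ergodic Gibbs states are exactly the $q$ ordered ones \cite{Pf}. Then $\cM$ has two points and Theorem~\ref{thm:general} applies.

\subsection{Related work}
To our knowledge, van Beijeren's range $\beta>\beta_c(d-1)$ was the best available for part (i) of the Question. The closest precedents of Theorem~\ref{thm:rigid} concern height functions: the localization of SOS at all temperatures by Bricmont, Fontaine and Lebowitz \cite{BFL}, and the work of G\"opfert and Mack \cite{GM} on the Discrete Gaussian model over $\Z^3$. The rigidity of sloped height functions over $\Z^3$ and in higher dimensions is studied in \cite{AGP}. For the low-temperature Ising interface in $d=3$, see \cite{GL} in the horizontal case and \cite{LL} in the tilted case.

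That the Ising interface detaches from a hard floor follows from the work of Fr\"ohlich and Pfister \cite{FP}, without a rate. A logarithmic height was proved for $d=3$ and large $\beta$ by Chen, Gheissari and Lubetzky \cite{CGL}. For height functions at low temperature, the picture of \cite{CLMST} has been refined in \cite{CKL,CL,Scal}, among others.

Our main tool is the Gaussian domination bound of Fr\"ohlich, Simon and Spencer \cite{FSS}. Transferring it to a pure state by means of a small field is a standard device; Biskup and Chayes \cite{BC} used it to exclude values of the bulk magnetization. Section~\ref{sec:local} adapts De Giorgi's density estimate for minimal surfaces; see \cite{BI} for related stability estimates for coarse-grained Ising interfaces.

Several problems remain. We do not prove that the step free energy is positive, or that the Wulff crystal has facets, for all $\beta>\beta_c$. We do not identify the constant in Theorem~\ref{thm:floor}. Our method says nothing about the existence of a rough phase in $d=3$.

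\subsection{On the variance of a column}
Confine the interface to a slab, with minus spins below and plus spins above. Regard each vertical column as a single vector-valued spin. The model is then a nearest-neighbor ferromagnet on $\Z^{d-1}$, and the vertical couplings and the two walls are part of the a priori measure of a column. Gaussian domination holds for every a priori measure. Since $\Z^{d-1}$ is transient, it gives, in a pure state of the slab,
\begin{equation}\label{eq:idea}
\Var\Big(\sum_{z\in I}\si_{(0,z)}\Big)\le C|I|
\end{equation}
for every interval $I$, uniformly in the thickness of the slab. Place $I$ where the mean magnetization changes sign. If the interface were rough, $I$ would lie entirely in one phase or entirely in the other, each with probability about $1/2$. The variance would then be about $(m^*|I|)^2$, contradicting \eqref{eq:idea}.

This already answers part (i) of the Question. For Theorem~\ref{thm:rigid} we must also show that the sign change occurs at the middle of the slab (Section~\ref{sec:slab}), and that thin filaments of the minus phase, which \eqref{eq:idea} does not detect, are exponentially unlikely (Section~\ref{sec:local}). A reflection inequality then carries the estimate to finite volumes. For Theorem~\ref{thm:floor} we deduce that the repulsion between the interface and a wall decays exponentially with their distance, and we balance it against a polynomially small field.

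\section{General tools}\label{sec:tools}

Until Section~\ref{sec:general} we consider the Ising model with $d\ge4$ and $\beta>\beta_c$. An external field $(h_x)$ adds $\sum_xh_x\si_x$ to the exponent in \eqref{eq:ising}.

\subsection{Monotonicity}
We write $\preceq$ for stochastic domination, and we regard the boundary spins as part of the configuration. By the FKG inequality, Ising measures increase with the field and with the boundary condition. Freezing a spin to $\pm1$ amounts to sending its field to $\pm\infty$.

Consider the model on an infinite set of sites, with given fields and given spins outside the set. Its \emph{minimal} and \emph{maximal} Gibbs states are the monotone limits obtained by freezing all but finitely many spins of the set to $-1$, respectively $+1$. See \cite[Chapters~3 and~6]{FV} for these facts.

\begin{lemma}\label{lem:prop}
Let $\mu\preceq\mu'$ and $x\sim y$. Suppose that under both measures the conditional law of $\si_y$ given the other spins is that of the Ising model, with the same field $h_y\in[-1,1]$. Then, with $\kappa=\beta/\cosh^2(2d\beta+1)$,
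\[
\mu'(\si_y)-\mu(\si_y)\ge\kappa\big(\mu'(\si_x)-\mu(\si_x)\big).
\]
\end{lemma}
\begin{proof}
Under both measures, $\si_y$ has the same mean as $F=\tanh(h_y+\beta\sum_{y'\sim y}\si_{y'})$. The function $F-\kappa\si_x$ is increasing.
\end{proof}

The next lemma is in essence contained in \cite{vB,MM}. We recall its proof in Appendix~\ref{app:fold}.

\begin{lemma}\label{lem:fold}
If $\La\subset\La'$ are finite and symmetric, and $x=(u,z)\in\La$ has $z\ge1$, then $\mu^\eta_\La(\si_x)\ge\mu^\eta_{\La'}(\si_x)$.
\end{lemma}

\subsection{The ordered phase}
We use three known results on the bulk phases, all valid for $d\ge3$ and every $\beta>\beta_c$.

\begin{theorem}[Bodineau \cite{Bo2}]\label{thm:TI}
Every translation-invariant Gibbs state at zero field is a convex combination of $\mu^+$ and $\mu^-$.
\end{theorem}

Let $\phi^\zeta_Q$ be the random-cluster measure with parameters $p=1-e^{-2\beta}$ and $q=2$ on the edges of a cube $Q$, with boundary wiring $\zeta$; see \cite{Gr}. The superscripts $0$ and $1$ denote the free and wired conditions. Set $\partial Q_r=Q_r\setminus Q_{r-1}$.

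\begin{definition}
The \emph{$K$-block} centered at $y$ is the set of sites in $y+[-K/2,K/2)^d$. It is \emph{good} if the open edges of $y+Q_{3K}$ form exactly one cluster of diameter at least $K$, and this \emph{long cluster} meets every $K$-block contained in $y+Q_{3K}$. Otherwise it is \emph{bad}.
\end{definition}

\begin{theorem}[Pisztora \cite{Pi}, Bodineau \cite{Bo1}]\label{thm:coarse}
For all $K$ and $\zeta$, the $\phi^\zeta_{Q_{6K}}$-probability that the $K$-block centered at the origin is bad is at most $Ce^{-cK}$.
\end{theorem}

\begin{theorem}[Duminil-Copin, Goswami, Raoufi \cite{DGR}]\label{thm:mix}
For every edge $e$ of $Q_K$, we have $\phi^1_{Q_{2K}}(e\text{ is open})-\phi^0_{Q_{2K}}(e\text{ is open})\le Ce^{-cK}$.
\end{theorem}

We need the following consequences, derived in Appendix~\ref{app:bulk}. For all $K$ and $\zeta$,
\begin{equation}\label{eq:bulk}
\big|\phi^\zeta_{Q_{2K}}(0\leftrightarrow\partial Q_K)-m^*\big|\le Ce^{-cK},
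\qquad
m^*\le\mu^+_{Q_K}(\si_0)\le m^*+Ce^{-cK}.
\end{equation}

\subsection{Gaussian domination along the interface}
Let $\T=(\Z/2M\Z)^D$, and let $\Delta f(u)=\sum_{u'\sim u}(f(u')-f(u))$.

\begin{theorem}[Fr\"ohlich, Simon, Spencer \cite{FSS}]\label{thm:FSS}
Let $\rho$ be any compactly supported probability measure on $\R^N$. Let $(S_u)_{u\in\T}$ have law proportional to $\exp(\beta\sum_{u\sim u'}S_u\cdot S_{u'})\prod_u\rho(dS_u)$. For every $g:\T\to\R^N$ with $\sum_ug_u=0$,
\[
\bbE\exp\Big(\sum_ug_u\cdot S_u\Big)\le\exp\Big(\frac1{2\beta}\langle g,(-\Delta)^{-1}g\rangle\Big).
\]
\end{theorem}

Fix $3\le D\le d-1$, and write sites as $(u,v)\in\Z^D\times\Z^{d-D}$. Except in the proof of Theorem~\ref{thm:tilt}, we take $D=d-1$. Let $G$ be the Green function of $-\Delta$ on $\Z^D$, so that $0<G(u)\le C(1+|u|)^{2-D}$. For finitely supported $g:\Z^d\to\R$ put
\[
\cE(g)=\sum_v\sum_{u,u'}g(u,v)\,G(u-u')\,g(u',v).
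\]

\begin{definition}
A law $\mu$ on spin configurations is \emph{sub-Gaussian} if, for all finitely supported $g$,
\begin{equation}\label{eq:G}
\mu\Big(\exp\sum_xg_x\big(\si_x-\mu(\si_x)\big)\Big)\le\exp\big(\cE(g)/\beta\big).
\end{equation}
\end{definition}

This property is preserved by translations and by weak limits.

\begin{proposition}\label{prop:G}
Let $V\subset\Z^{d-D}$. Consider the Ising model on $\Z^D\times V$, with an external field and with boundary spins that depend only on the coordinate $v$. Its minimal Gibbs state is sub-Gaussian.
\end{proposition}

\begin{proof}
For infinite $V$, the minimal state is the increasing limit of the minimal states on $\Z^D\times V'$, where $V'\uparrow V$ is finite and the spins over $V\setminus V'$ are frozen to $-1$. So assume that $V$ is finite. We may also assume that $g$ is supported on $\Z^D\times V$, since frozen layers add nothing to the left side of \eqref{eq:G} and add a nonnegative amount to $\cE(g)$.

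Add a uniform field $h$. The pressure is convex in $h$. At a point of differentiability the minimal and maximal states have the same magnetization, so they coincide and the Gibbs state is unique \cite{LM}. The minimal state is left-continuous in $h$, because its expectation of an increasing local function is a supremum of continuous increasing functions of $h$. Letting $h\uparrow0$ along points of differentiability, we see that it suffices to treat the case of a unique Gibbs state $\mu$.

In this case $\mu$ is the limit of the measures on $\T\times V$ as $M\to\infty$. On $\T\times V$ the columns $S_u=(\si_{(u,v)})_{v\in V}$ have a law of the form in Theorem~\ref{thm:FSS}, with $\rho$ collecting the interactions within a column, the fields and the boundary terms.

For $w\in\Z^D$ let $g^w(u,v)=g(u-w,v)$. The function $g-g^w$ has zero sum in each layer, so Theorem~\ref{thm:FSS} applies to it. In Fourier variables, the quadratic form in that theorem is a Riemann sum of a bounded function, and it converges to $\cE(g-g^w)$. Thus
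\[
\mu\big(e^{\langle g,\si\rangle}e^{-\langle g^w,\si\rangle}\big)\le\exp\big(\cE(g-g^w)/2\beta\big).
\]
Let $|w|\to\infty$. Then $\cE(g-g^w)\to2\cE(g)$, since $G$ vanishes at infinity. The state $\mu$ is invariant under $\Z^D$ and has a trivial tail, so the left side converges to $\mu(e^{\langle g,\si\rangle})\mu(e^{-\langle g,\si\rangle})$. Jensen's inequality for the second factor gives \eqref{eq:G}.
\end{proof}

For a finite nonempty set $A$ let $\Capa(A)=|A|^2/\cE(\mathbf 1_A)$. Suppose that $\mu$ is sub-Gaussian and $\mu(\si_x)\ge m^*/2$ for all $x\in A$. Applying \eqref{eq:G} to $g=-\lambda\mathbf 1_A$ and optimizing over $\lambda>0$ gives
\begin{equation}\label{eq:tail}
\mu\Big(\sum_{x\in A}\si_x\le0\Big)\le e^{-c_0\Capa(A)},\qquad c_0=\beta(m^*)^2/16 .
\end{equation}

Call $\mu$ \emph{$\bn$-monotone} if $T_x\mu\preceq T_y\mu$ whenever $\bn\cdot x\le\bn\cdot y$.

\begin{lemma}\label{lem:ends}
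Let $\bn\ne0$, and let $\mu$ be a zero-field Gibbs state on $\Z^d$ that is sub-Gaussian and $\bn$-monotone. As $\bn\cdot y\to+\infty$, the states $T_y\mu$ converge either to $\mu^+$ or to $\mu^-$. The same holds as $\bn\cdot y\to-\infty$.
\end{lemma}

\begin{proof}
The limit exists by monotonicity. It is a translation-invariant, sub-Gaussian Gibbs state. By Theorem~\ref{thm:TI} it equals $a\mu^++(1-a)\mu^-$ for some $a\in[0,1]$. Let $X=\sum_{j=1}^k\si_{je_d}$. In this mixture $\Var X\ge4a(1-a)(m^*k)^2$. The sites $je_d$ have distinct coordinates $v$, so expanding \eqref{eq:G} to second order gives $\Var X\le2G(0)k/\beta$. Letting $k\to\infty$ shows that $a\in\{0,1\}$.
\end{proof}

\section{The interface in a slab}\label{sec:slab}

Consider the slab $\Z^{d-1}\times[1,n]$, with minus spins below it and plus spins above it. Let $\nu^h_n$ be its minimal Gibbs state in a uniform field $h$, and let $\nu_n=\nu_n^0$. These states are invariant under horizontal translations, and they are sub-Gaussian by Proposition~\ref{prop:G}. Lowering both walls by one unit increases the measure, so
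\begin{equation}\label{eq:shift}
\nu_n^h\text{ is $e_d$-monotone.}
\end{equation}
Let $m_n(z)=\nu_n(\si_{(0,z)})$, and let $M_n(z)$ be the corresponding profile of the maximal state. Reflecting the slab and flipping all spins exchanges the two states. Hence
\begin{equation}\label{eq:sym}
m_n(z)\le M_n(z)=-m_n(n+1-z).
\end{equation}

A priori, the interface of $\nu_n$ could be attached to the upper wall. The next lemma rules this out. Its quantitative form will be used for Theorem~\ref{thm:floor}.

\begin{lemma}\label{lem:center}
Let $n\ge2$ and $W=[1,\ell]^{d-1}\times[1,n]$. There is $u\in[1,\ell]^{d-1}$ such that, for all $1\le z\le n-1$,
\[
\mu^\eta_W(\si_{(u,z)})\le m_{n-1}(z)+C^n/\ell .
\]
In particular, $M_n(z)\le m_{n-1}(z)$.
\end{lemma}

\begin{proof}
Let $\pi^\pm_\lambda$ be the measure on $W$ with minus spins below, plus spins above, spins $\pm$ on the lateral sides, and a field $\lambda\in[0,1]$ on the layer $z=n$. Let $Z^\pm_\lambda$ be its partition function, and put $\delta_\lambda(x)=\pi^+_\lambda(\si_x)-\pi^-_\lambda(\si_x)\ge0$. Since $|\log(Z^+_\lambda/Z^-_\lambda)|\le Cn\ell^{d-2}$,
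\[
\int_0^1\sum_u\delta_\lambda(u,n)\,d\lambda=\log\frac{Z^+_1}{Z^-_1}-\log\frac{Z^+_0}{Z^-_0}\le Cn\ell^{d-2}.
\]
So there are $\lambda$ and $u$ with $\delta_\lambda(u,n)\le Cn/\ell$. Applying Lemma~\ref{lem:prop} along the column of $u$, we get $\delta_\lambda(u,z)\le\kappa^{-(n-z)}Cn/\ell$ for all $z$.

Now $\mu^\eta_W=\pi^+_0\preceq\pi^+_\lambda$. Also $\pi^-_\lambda\preceq\nu_{n-1}$, as one sees by freezing layer $n$ to $+1$. This proves the first claim. The second follows by letting $\ell\to\infty$, because $M_n(z)\le\mu^\eta_W(\si_{(u,z)})$.
\end{proof}

\begin{proposition}\label{prop:half}
There is $z_0=z_0(d,\beta)$ such that $m_n(z)\ge m^*/2$ for all $n$ and all $z\ge n/2+z_0$.
\end{proposition}

\begin{proof}
Let $n/2+1\le z\le n$. By \eqref{eq:shift} and \eqref{eq:sym},
\[
M_{n+1}(z)\ge m_{n+1}(z)\ge m_{n+1}(n+2-z)=-M_{n+1}(z).
\]
Together with Lemma~\ref{lem:center}, this gives $m_n(z)\ge M_{n+1}(z)\ge0$.

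Suppose that the proposition fails. Then there are $z_j\le n_j$ with $z_j-n_j/2\to\infty$ and $m_{n_j}(z_j)<m^*/2$. Translate $\nu_{n_j}$ so that height $\lceil n_j/2\rceil+1$ becomes height $0$, and take a subsequential limit $\mu$. Both walls recede, so $\mu$ is a zero-field Gibbs state on $\Z^d$. It is sub-Gaussian and $e_d$-monotone, and it satisfies $0\le\mu(\si_{(0,z)})\le m^*/2$ for all $z\ge0$. This contradicts Lemma~\ref{lem:ends}.
\end{proof}

\section{Local relaxation to the plus phase}\label{sec:local}

In this section we show that the concentration bound \eqref{eq:tail} in a cube forces the plus phase at its center, up to an exponentially small error.

\begin{proposition}\label{prop:local}
Let $\mu=\mu^\xi_\La$ be a zero-field Ising measure with an arbitrary boundary condition, and let $x+Q_{4R}\subset\La$. Suppose that every nonempty $A\subset x+Q_{4R}$ satisfies
\begin{equation}\label{eq:hyp}
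\mu\Big(\sum_{y\in A}\si_y\le0\Big)\le2e^{-c_0\Capa(A)}.
\end{equation}
Then $\mu(\si_x)\ge m^*-Ce^{-cR}$.
\end{proposition}

We may assume that $R$ is large. In this section ``with high probability'' (w.h.p.) means with probability at least $1-Ce^{-cR}$.

\subsection{Preliminaries}
Let $\bbP$ be the Edwards--Sokal coupling for $\mu$. Its edge marginal is the wired random-cluster measure, conditioned on the event $\mathcal D$ that no open path joins a plus boundary site to a minus boundary site. Given the edges, the spins are $\pm1$ on $\cC^\pm$, and all other clusters receive independent fair signs. In particular,
\begin{equation}\label{eq:ES}
\mu(\si_x)=\bbP(x\in\cC^+)-\bbP(x\in\cC^-).
\end{equation}
We record three observations.

First, if $\cC^+$ misses $A$, then $\sum_{y\in A}\si_y\le0$ with conditional probability at least $1/2$. So \eqref{eq:hyp} gives
\begin{equation}\label{eq:miss}
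\bbP(\cC^+\cap A=\emptyset)\le4e^{-c_0\Capa(A)}.
\end{equation}
Let $A$ be a union of $j$ $K$-blocks whose height ranges are disjoint. It meets $jK$ layers, each in a $(d-1)$-dimensional cube of side $K$. Each such cube contributes at most $CK^{d+1}$ to $\cE(\mathbf 1_A)$. Therefore
\begin{equation}\label{eq:cap}
\Capa(A)\ge cjK^{d-2}\ge cjK^2 .
\end{equation}

Second, consider a good block with $y+Q_{3K}\subset\La$. If it meets $\cC^+$ or $\cC^-$, then its long cluster is contained in that set. Hence:
\begin{equation}\label{eq:good}
\text{if a good block meets $\cC^-$, then it misses $\cC^+$, and all adjacent blocks meet $\cC^-$.}
\end{equation}

Third, let $Q\subset\La$ be a cube, and condition on the edges that are not edges of $Q$. Let $S(Q)$ be the set of sites of $Q$ that these edges join to the minus boundary. It is a subset of $\cC^-$ lying on the inner boundary of $Q$. The conditional law of the edges of $Q$ is $\phi^\zeta_Q(\,\cdot\mid\mathcal D)$ for some $\zeta$. Closing all edges of $Q$ at the sites of $S(Q)$ guarantees $\mathcal D$, so $\phi^\zeta_Q(\mathcal D)\ge(1-p)^{2d|S(Q)|}$. It follows that, for every event $F$ determined by the edges of $Q$,
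\begin{equation}\label{eq:cut}
\bbP\big(F,\ |S(Q)|\le s\big)\le e^{Cs}\sup_\zeta\phi^\zeta_Q(F).
\end{equation}
If $S(Q)=\emptyset$, the conditioning on $\mathcal D$ has no effect.

\subsection{Removing the minus cluster}
For a site $y$, let $\cG_y$ be the event that the $\lfloor R/20\rfloor$-block centered at $y$ is good and meets $\cC^+$.

\begin{lemma}\label{lem:DG}
For each $y\in x+Q_R$, the event $\cG_y$ holds w.h.p.
\end{lemma}

\begin{proof}
Take $y$ as the origin, so that \eqref{eq:miss} holds for all $A\subset Q_{3R}$. We use blocks centered on $K\Z^d$. Put
\[
v(r)=|\cC^-\cap Q_r|,\qquad s(r)=|\cC^-\cap\partial Q_r|,
\]
and let $N_K(r)$ be the number of bad $K$-blocks whose center $y'$ satisfies $y'+Q_{6K}\subset Q_r$.

\smallskip\noindent\emph{Step 1: bad blocks are controlled by $s(r)$.}
Let $(\log R)^2\le K\le R$ and $r\le3R$. Among any $t$ blocks there are at least $t/13^d$ whose cubes $y'+Q_{6K}$ are disjoint. Each has at most $|Q_{3R}|$ possible locations, and $K\gg\log R$. So Theorem~\ref{thm:coarse} and the domain Markov property give
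\[
\phi^\zeta_{Q_r}(N_K(r)\ge t)\le e^{-cKt}\qquad(t>0).
\]
By \eqref{eq:cut}, for a sufficiently large $C_1$ and every $s$,
\[
\bbP\big(s(r)=s,\ KN_K(r)\ge C_1s+R/100\big)\le e^{-cR}.
\]
There are polynomially many choices of $r$, $K$ and $s$. Hence, w.h.p.,
\begin{equation}\label{eq:star}
KN_K(r)\le C_1s(r)+R/100\qquad\text{for all $r\le3R$ and $(\log R)^2\le K\le R$.}
\end{equation}

\smallskip\noindent\emph{Step 2: the minus cluster has polynomially small density.}
Take $K=\lfloor R^{1/d}\rfloor$ and consider the $K$-blocks meeting $Q_{2R}$. By \eqref{eq:star} with $r=3R$, the bad ones cover at most $CR^{d-1}K^{d-1}\le CR^d/K$ sites.

Let $j=\lceil R/K^2\rceil$. By \eqref{eq:miss} and \eqref{eq:cap}, the probability that $\cC^+$ misses $j$ of these blocks, lying in distinct horizontal layers of blocks, is at most $4(CR^d)^je^{-cjK^2}\le Ce^{-cR}$. So w.h.p.\ the blocks missed by $\cC^+$ lie in at most $R/K^2$ such layers, and they cover at most $CR^d/K$ sites.

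By \eqref{eq:good}, the remaining blocks do not meet $\cC^-$. Thus, w.h.p.,
\begin{equation}\label{eq:init}
v(2R)\le R^{\,d-1/(2d)}.
\end{equation}

\smallskip\noindent\emph{Step 3: iteration.}
Assume \eqref{eq:star} and \eqref{eq:init}; this step is deterministic. Let $J=2d^3$ and $K=\lceil(\log R)^2\rceil$. We claim that, for $R+R/J\le r_1\le2R$ and $2\le a\le d-1/(2d)$,
\begin{equation}\label{eq:iter}
v(r_1)\le R^a\quad\Longrightarrow\quad v(r_1-R/J)\le R^{\,a-1/(2d^2)}.
\end{equation}
By averaging, there is an integer $r\in[r_1-R/(2J),r_1]$ with $s(r)\le CR^{a-1}$. Since $a\ge2$, \eqref{eq:star} gives $N_K(r)\le CR^{a-1}$.

The $K$-blocks meeting $Q_{r_1-R/J}$ form a cube of blocks, and every bad one among them is counted by $N_K(r)$. Let $U$ be the set of these blocks that meet $\cC^-$. Then $|U|\le v(r_1)\le R^a$, which is less than half of the total number. By \eqref{eq:good}, a block of $U$ that has a neighbor in the cube but not in $U$ is bad. The isoperimetric inequality in a cube therefore gives $|U|\le CN_K(r)^{d/(d-1)}$, and so
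\[
v(r_1-R/J)\le CK^dR^{(a-1)d/(d-1)}.
\]
This proves \eqref{eq:iter}, because
\[
a-\frac{(a-1)d}{d-1}=\frac{d-a}{d-1}\ge\frac1{2d(d-1)}>\frac1{2d^2}.
\]
Starting from \eqref{eq:init}, fewer than $J$ applications of \eqref{eq:iter} give $v(R)\le R^{2-1/(2d^2)}$.

\smallskip\noindent\emph{Conclusion.}
By averaging once more, there is $r\in[R/2,R]$ with $s(r)=o(R)$. Take $K=\lfloor R/20\rfloor$, so that $Q_{6K}\subset Q_r$. Then \eqref{eq:star} gives $KN_K(r)<K$, and the $K$-block centered at the origin is good. By \eqref{eq:miss} and \eqref{eq:cap} it meets $\cC^+$ w.h.p.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:local}]
Let $K=\lfloor R/20\rfloor$ and $Q=x+Q_{2K}$. On $\cG_y$ we have $y\notin\cC^-$. By Lemma~\ref{lem:DG} and a union bound, w.h.p.\ $\cC^-$ misses $Q$. In particular, w.h.p.\ $x\notin\cC^-$ and $S(Q)=\emptyset$.

The event $S(Q)=\emptyset$ is determined by the edges outside $Q$. On this event, the conditional law inside $Q$ is an unconditioned measure $\phi^\zeta_Q$. So by \eqref{eq:bulk},
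\[
\bbP(x\leftrightarrow x+\partial Q_K)\ge m^*-Ce^{-cR}.
\]
If this connection occurs together with $\cG_x$, then $x$ belongs to the long cluster of its block, and hence to $\cC^+$. The result follows from \eqref{eq:ES}.
\end{proof}

\begin{corollary}\label{cor:slab}
For all $n$ and all $n/2<z\le n$, we have $m_n(z)\ge m^*-Ce^{-c(z-n/2)}$.
\end{corollary}

\begin{proof}
Let $t=z-n/2$. By adjusting $C$ we may assume that $t$ is large. Suppose first that $t\le n/4$, and let $R=\lfloor t/10\rfloor$. The cube $(0,z)+Q_{4R}$ lies in the slab and above height $n/2+z_0$. By Proposition~\ref{prop:half}, $\nu_n$ satisfies \eqref{eq:tail} for every subset $A$ of this cube. There are finitely many such subsets, so all sufficiently large finite-volume approximations of $\nu_n$ satisfy \eqref{eq:hyp}. Apply Proposition~\ref{prop:local} to them and pass to the limit.

If $t>n/4$, then $m_n(z)\ge m_n(\lfloor3n/4\rfloor)\ge m^*-Ce^{-cn}$ by \eqref{eq:shift}.
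\end{proof}

\section{Proof of Theorems~\ref{thm:rigid} and~\ref{thm:floor}}

\subsection{Proof of Theorem~\ref{thm:rigid}}
The equality in \eqref{eq:main} holds by symmetry. Choose a box $\La'=[-k,k]^{d-1}\times[1-k,k]$ containing $\La$. The measure $\mu^\eta_{\La'}$ dominates the minimal state of the slab $\Z^{d-1}\times[1-k,k]$, which is a translate of $\nu_{2k}$. By Lemma~\ref{lem:fold} and Corollary~\ref{cor:slab},
\[
\mu^\eta_\La(\si_x)\ge\mu^\eta_{\La'}(\si_x)\ge m_{2k}(k+z)\ge m^*-Ce^{-cz}.
\]

By Lemma~\ref{lem:fold}, for $z\ge1$ the magnetization at $(u,z)$ converges to its infimum over symmetric sets. The infimum does not depend on $u$; call it $m(z)$. For $z\le0$ the limit is $m(z)=-m(1-z)$.

Let $\mu$ be a limit point of the measures $\mu^\eta_{\La'}$ as $k\to\infty$. It is a Gibbs state, so $m(z)\le m^*$. Lowering the box and the boundary condition together by one unit increases the measure, so $\mu\preceq T_{e_d}\mu$. Apply Lemma~\ref{lem:prop} to this pair. If one increment $m(z+1)-m(z)$ vanishes, then so do the adjacent increments, and hence all of them. This is impossible, since $m(z)\to\pm m^*$ as $z\to\pm\infty$. So $m$ is strictly increasing, and in particular $m(z)<m^*$. \qed

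\subsection{Proof of Corollary~\ref{cor:FK}}
The event $\mathcal D$ is decreasing. By the FKG inequality for the wired measure and by \eqref{eq:bulk},
\[
\bbP(x\in\cC^+)+\bbP(x\in\cC^-)\le\mu^+_\La(\si_x)\le m^*+Ce^{-cL}.
\]
Subtracting \eqref{eq:ES} and using \eqref{eq:main} gives the first claim. The second follows from a union bound and symmetry. \qed

\subsection{The free energy of the interface in a slab}
Let $W_n=[-M,M]^{d-1}\times[1,n]$. Let $Z^\pm_n(h)$ be the partition function on $W_n$ in a uniform field $h$, with spins $\pm$ on the floor and plus spins on the other sides. Define
\[
\tau_n(h)=\lim_{M\to\infty}(2M+1)^{-(d-1)}\log\frac{Z_n^+(h)}{Z_n^-(h)} .
\]
This is a difference of two slab pressures. The ratio $Z_n^-/Z_n^+$ is the expectation of the decreasing function $\exp(-2\beta\sum_u\si_{(u,1)})$ under the plus measure on $W_n$, and that measure decreases with $n$. Together with the trivial bound on the effect of the field, this gives
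\begin{equation}\label{eq:taumono}
\tau_n(h)\le\tau_k(h)\le\tau_k(0)+2kh\qquad(n\ge k,\ h\ge0).
\end{equation}

\begin{lemma}\label{lem:tau}
For $n\ge k$, we have $\tau_k(0)-\tau_n(0)\le Ce^{-ck}$.
\end{lemma}

\begin{proof}
It suffices to show that $\tau_{n-1}(0)-\tau_n(0)\le Ce^{-cn}$ for large $n$. Let $j=\lfloor3n/4\rfloor$. Given the spins in layer $j$, let $e^\Psi$ be the partition function of the layers $j+1,\dots,n$ divided by that of the layers $j+1,\dots,n-1$, both with plus spins above and on the sides. Flipping one spin in layer $j$ changes $\Psi$ by at most $4\beta$.

Let $\pi=\mu^\eta_{W_n}$ and $\pi'=\mu^+_{W_{n-1}}$. Then $Z^+_n/Z^+_{n-1}=\pi'(e^\Psi)$ and $Z^-_{n-1}/Z^-_n=\pi(e^{-\Psi})$. By Jensen's inequality, and then by a monotone coupling of $\pi\preceq\pi'$,
\[
\log\frac{Z^+_{n-1}}{Z^-_{n-1}}-\log\frac{Z^+_n}{Z^-_n}\le\pi(\Psi)-\pi'(\Psi)\le2\beta\sum_u\big(\pi'(\si_{(u,j)})-\pi(\si_{(u,j)})\big).
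\]
By Corollary~\ref{cor:slab}, $\pi(\si_{(u,j)})\ge m_n(j)\ge m^*-Ce^{-cn}$. By \eqref{eq:bulk}, $\pi'(\si_{(u,j)})\le m^*+Ce^{-cn}$ whenever $|u|\le M-n$. Divide by the area of the base and let $M\to\infty$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:floor}}
(i) Let $n=2L$ and $h_0=L^{-d-1}$. Take $k=\lceil C\log L\rceil$, with $C$ so large that the bound in Lemma~\ref{lem:tau} is at most $h_0$. By \eqref{eq:taumono},
\[
\tau_n(h_0)-\tau_n(0)\le(2k+1)h_0 .
\]
The function $\tau_n$ is Lipschitz. For all but countably many $h$, both slab models have a unique Gibbs state, and $\tau_n'(h)$ is the difference of their magnetizations summed over a column. For $h>0$, the state with a plus floor dominates both $\nu_n^h$ and $\mu^+$. So there is $h\in(0,h_0)$ with
\[
\sum_{z=1}^n\big(m^*-\nu_n^h(\si_{(0,z)})\big)_+\le\tau_n'(h)\le2k+1 .
\]
The summands decrease with $z$ by \eqref{eq:shift}. Hence $\nu^h_n(\si_{(0,z)})\ge m^*/2$ for all $z\ge C_2\log L$, with a suitable constant $C_2$. In particular $\nu^h_n$ satisfies \eqref{eq:tail} for every set $A$ above this height.

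Let $\La'=[-2L,2L]^{d-1}\times[1,2L]$. The measure on $\La'$ with boundary condition $\eta$ and field $h$ dominates $\nu_n^h$. Removing the field changes probabilities by a factor at most $e^{2h|\La'|}\le2$. Thus the zero-field measure $\mu^\eta_{\La'}$ satisfies \eqref{eq:hyp} for every $A\subset\La'$ above height $C_2\log L$.

Apply Proposition~\ref{prop:local} with $R=\lceil C_3\log L\rceil$ and $C_3$ large. For every $x=(u,z)\in\La$ with $z\ge C_2\log L+4R$, we get $\mu^\eta_{\La'}(\si_x)\ge m^*-L^{-1}$. Finally, $\mu^\eta_\La\succeq\mu^\eta_{\La'}$, since the former is obtained by freezing spins to $+1$.

\smallskip
(ii) Apply Lemma~\ref{lem:center} with $\ell=\lfloor L/2\rfloor$ and $n=\lfloor c_1\log L\rfloor$, where $c_1$ is so small that the error term there is at most $L^{-1/2}$. Translate $W$ horizontally so that the column provided by the lemma is the given column $u$. Then $W\subset\La$, and so $\mu^\eta_\La\preceq\mu^\eta_W$. For $z\le n/4$, \eqref{eq:sym} and Corollary~\ref{cor:slab} give
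\[
\mu^\eta_\La(\si_{(u,z)})\le m_{n-1}(z)+L^{-1/2}\le-m_{n-1}(n-z)+L^{-1/2}\le-m^*+Ce^{-cn}+L^{-1/2}.
\]
This completes the proof. \qed

\section{Proof of Theorems~\ref{thm:tilt} and~\ref{thm:general}}\label{sec:general}

In both proofs the walls are replaced by a weak field that changes sign.

\subsection{Proof of Theorem~\ref{thm:tilt}}
Assume that the first three coordinates of $\bn$ vanish, and take $D=3$. For $\varepsilon>0$, let $\mu_\varepsilon$ be the minimal Gibbs state on $\Z^d$ for the field equal to $\varepsilon$ where $\bn\cdot x\ge0$ and to $-\varepsilon$ elsewhere. It is sub-Gaussian by Proposition~\ref{prop:G}, and it is $\bn$-monotone by the FKG inequality.

As $\bn\cdot y\to\pm\infty$, the states $T_y\mu_\varepsilon$ converge to the unique Gibbs state in the uniform field $\pm\varepsilon$, whose magnetization has the sign of the field. Fix a lattice unit vector $e$ with $\bn\cdot e>0$. There is $y_\varepsilon\in\Z e$ with
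\[
\mu_\varepsilon(\si_{y_\varepsilon})\le0\le\mu_\varepsilon(\si_{y_\varepsilon+e}).
\]
Let $\mu$ be a limit point of $T_{y_\varepsilon}\mu_\varepsilon$ as $\varepsilon\to0$. It is a zero-field Gibbs state, sub-Gaussian and $\bn$-monotone, with $\mu(\si_0)\le0\le\mu(\si_e)$. By Lemma~\ref{lem:ends}, $T_y\mu\to\mu^\pm$ as $\bn\cdot y\to\pm\infty$.

For $d\ge5$ there are uncountably many admissible vectors $\bn$. Let $w_\bn$ be the extremal decomposition of the corresponding state. Every Gibbs state $\nu$ has $|\nu(\si_y)|\le m^*$. Therefore $\nu(\si_y)\to\pm m^*$ in $w_\bn$-probability as $\bn\cdot y\to\pm\infty$. If $\bn\ne\bn'$, there is a sequence $y_j$ with $\bn\cdot y_j\to+\infty$ and $\bn'\cdot y_j\to-\infty$, so $w_\bn$ and $w_{\bn'}$ are mutually singular. A countable set cannot carry uncountably many mutually singular probability measures. \qed

\subsection{Proof of Theorem~\ref{thm:general}}
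Choose $a\notin\cM$ with $\inf\cM<a<\sup\cM$. Take $D=d-1$, and consider the model on $\T\times(\Z/2H\Z)$ with a field $h_z$ acting on $S^1$ in layer $z$. As $M\to\infty$, the pressure per column converges to a convex function of $h\in\R^{2H}$. Given $\varepsilon>0$, choose a point of differentiability $h$ with
\[
|h_z-\varepsilon|\le1/H\quad(1\le z\le H),\qquad|h_z+\varepsilon|\le1/H\quad(H<z\le2H).
\]
At such a point the average of $S^1$ over each layer converges in $L^2$ to a constant.

Let $I$ be a set of layers, let $X_u=\sum_{z\in I}S^1_{(u,z)}$, and let $\bar X$ be the average of $X_u$ over $u\in\T$. Apply Theorem~\ref{thm:FSS} to the columns, with linear functional $t(X_0-\bar X)$, and expand to second order in $t$. This gives
\[
\Var X_0=\bbE(X_0-\bar X)^2+\Var\bar X\le\frac{|I|}{\beta}\,G_\T(0)+\Var\bar X,
\]
where $G_\T$ is the kernel of $(-\Delta)^{-1}$ on functions of mean zero. As $M\to\infty$ we have $\Var\bar X\to0$, and $G_\T(0)\to G(0)$ because $D\ge3$. So any limit point $\mu_{H,\varepsilon}$ satisfies
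\begin{equation}\label{eq:vargen}
\Var\Big(\sum_{z\in I}S^1_{(0,z)}\Big)\le G(0)|I|/\beta\qquad\text{for all }I.
\end{equation}

Average the vertical translates of $\mu_{H,\varepsilon}$ over the layers $1,\dots,H$. As $H\to\infty$, every limit point is a translation-invariant Gibbs state on $\Z^d$ in the uniform field $\varepsilon$. Its magnetization is a subgradient of the bulk pressure at $\varepsilon$, while every element of $\cM$ is a subgradient at $0$. By convexity this magnetization is at least $\sup\cM>a$. Likewise, the other $H$ layers give a magnetization at most $\inf\cM<a$.

Hence, for large $H=H(\varepsilon)$, there is a layer $z$ on the cycle with
\[
\mu_{H,\varepsilon}(S^1_{(0,z)})\le a\le\mu_{H,\varepsilon}(S^1_{(0,z+1)}).
\]
Translate this layer to height $0$, and let $\varepsilon\to0$ and $H(\varepsilon)\to\infty$ along a subsequence. We obtain a zero-field Gibbs state $\mu$ on $\Z^d$ that satisfies \eqref{eq:vargen} and $\mu(S^1_0)\le a\le\mu(S^1_{e_d})$.

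Suppose that $\mu$ is translation invariant. Then $\mu(S_0^1)=a$. Let $Y$ be the conditional expectation of $S^1_0$ given the invariant $\sigma$-field. By \eqref{eq:vargen}, $|I|^2\Var Y\le G(0)|I|/\beta$ for every finite $I$, so $Y=a$ almost surely. Thus almost every ergodic component of $\mu$ is a Gibbs state with magnetization $a$. This contradicts $a\notin\cM$. \qed

\appendix
\section{}

\subsection{Proof of Lemma~\ref{lem:fold}}\label{app:fold}
The proof uses an inequality of Lebowitz \cite{Leb}, which we derive as in \cite{EM}. On $\La'$, add a field $\lambda\ge0$ at the sites of $\La'\setminus\La$ with $z\ge1$, and a field $-\lambda$ at their mirror images. The measure is $\mu^\eta_{\La'}$ at $\lambda=0$, and it tends to $\mu^\eta_\La$ as $\lambda\to\infty$.

For $y$ in the upper half of $\La'$, put $s_y=(\si_y+\si_{\bar y})/2$ and $t_y=(\si_y-\si_{\bar y})/2$. Then $s_y^2+t_y^2=1$, and by symmetry $\si_x$ and $t_x$ have the same mean. Up to a constant, the exponent of the Gibbs weight is
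\[
2\beta\sum_{y\sim y'}(s_ys_{y'}+t_yt_{y'})+2\beta\sum_{y:\,y_d=1}s_y^2+\sum_ya_yt_y,
\]
where the $a_y\ge0$ are nondecreasing in $\lambda$. It therefore suffices to show that $\Cov(t_x,t_y)\ge0$ for all $y$.

Take an independent copy $(s',t')$, and at each site set
\[
A=t+t',\qquad B=t-t',\qquad E=s+s',\qquad F=s'-s .
\]
The exponent of the doubled system is a polynomial with nonnegative coefficients in these variables, and $\Cov(t_x,t_y)=\frac12\bbE[B_xB_y]$. After expanding the exponential, it remains to check that each single-site sum $\sum A^iB^jE^kF^l$ is nonnegative.

Changing the sign of $(t,t')$, changing the sign of $(s,s')$, and exchanging the two copies show that this sum vanishes unless $i,j,k,l$ have the same parity. If they are all even, the summand is nonnegative. If they are all odd, it is nonnegative because $ABEF=(t^2-t'^2)^2$. \qed

\subsection{Proof of \eqref{eq:bulk}}\label{app:bulk}
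Let $\phi^1$ be the infinite-volume wired measure, so that $\phi^1(0\leftrightarrow\infty)=m^*$. By Theorem~\ref{thm:mix} and a monotone coupling, the laws of the edges of $Q_K$ under $\phi^\zeta_{Q_{2K}}$ and under $\phi^1$ are within $Ce^{-cK}$ in total variation.

If the cluster of the origin reaches $\partial Q_j$ but not $\partial Q_{j+1}$, then the $j$-block centered at the origin is bad. Summing the bound of Theorem~\ref{thm:coarse} over $j\ge K$ gives
\[
0\le\phi^1(0\leftrightarrow\partial Q_K)-m^*\le Ce^{-cK}.
\]
This proves the first estimate. The second follows from $m^*\le\mu^+_{Q_{2K}}(\si_0)\le\phi^1_{Q_{2K}}(0\leftrightarrow\partial Q_K)$ and monotonicity in the volume. \qed

\end{document}
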